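# Every closed oriented four-manifold admits a metric with harmonic self-dual Weyl curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed oriented smooth four-manifold carries a Riemannian metric with $\delta W^+=0$. The conformal classes of such metrics approximate any given conformal class outside a set of arbitrarily small volume.

## 1. Introduction

An oriented Riemannian four-manifold has *harmonic self-dual Weyl curvature*, or is *half harmonic Weyl*, if $\delta W^+=0$. There are three classical sources of compact examples, and each is topologically restricted.

* Einstein metrics. These obey the Hitchin–Thorpe inequality [Be]. See [BL, Oz] for recent constructions.
* Anti-self-dual metrics. These require nonpositive signature. Taubes [Ta] proved that they exist on $M\#k\overline{\mathbb{CP}}{}^2$ for every $M$ and all large $k$.
* Derdziński's metrics $s^{-2}g$, where $g$ is Kähler with nowhere zero scalar curvature $s$ [De].

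The equation has strong rigidity properties [Gu, Wu, Le]. For example, Catino and Dameno [CD] show that a compact solution is conformally Kähler, up to a double cover, if the top eigenvalue of $W^+$ has multiplicity one everywhere. The full equation $\delta W=0$ is topologically obstructed [Bo, DS].

On an arbitrary four-manifold, only weakened equations had been solved. Catino, Mastrolia, Monticelli and Punzo [CMMP] found a *weak harmonic Weyl metric*, which minimizes $\mathrm{Vol}^{1/2}\int|\delta W|^2$ within one conformal class. They raised the same problem for
$$\mathfrak D^+(g)=\mathrm{Vol}(g)^{1/2}\int|\delta W^+|^2 .$$
Catino, Dameno and Mastrolia [CDM] solved it, again within one conformal class. We solve the equation $\delta W^+=0$ itself.

**Theorem.** *Every closed oriented smooth four-manifold $M$ admits a smooth metric $g$ with $\delta_gW_g^+=0$. Given a metric $g_0$ and $\varepsilon>0$, one can also arrange that:*

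1. *outside finitely many disjoint balls of total $g_0$-volume less than $\varepsilon$, a conformal multiple of $g$ is $\varepsilon$-close to $g_0$ in $C^0$;*
2. *$\int|W^+_g|^2>1/\varepsilon$, and $W_g^+$ has three distinct eigenvalues on a nonempty open set.*

Thus the infimum of $\mathfrak D^+$ over all metrics is always zero, and it is always attained. In contrast with Taubes' theorem, the manifold is not changed. The theorem applies, for instance, to $k\mathbb{CP}^2$ with $k\ge5$, where none of the three sources above is available. By (2), it gives infinitely many conformal classes on each $M$, including $S^4$.

**Method.** We write the equation as $W^+=f\psi$, $\delta\psi=0$, and treat the positive function $f$ as a control. Section 3 constructs an unobstructed solution on the standard $S^4$ from the 2-twist-spun trefoil. We then attach many small copies of this sphere to $M$. Each copy creates a pole of $\psi$. Section 4 finds an arrangement of poles for which the linearized obstructions are removed by *increasing* $f$. Section 5 solves the nonlinear problem.

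The use of many small summands is inspired by Taubes [Ta], and the use of a topologically trivial model by Lohkamp [Lo]. Lemma 3.2 is an infinitesimal relative of the Kähler rigidity in [De, Wu, Le].

## 2. The equation

Let $\Lambda=\Lambda^+$ and $V=S^2_0\Lambda$. Let $U$ be the irreducible summand of rank 8 in $T^*\otimes\Lambda$. We use the divergence $\delta:\Gamma(V)\to\Gamma(U)$ and the operator $T=\mathrm{pr}_U\nabla:\Gamma(\Lambda)\to\Gamma(U)$. An element of $V$ is *simple* if it has three distinct eigenvalues.

For a trace-free symmetric $h$, put $g_h=g(e^h\cdot,e^h\cdot)$. This metric has the same volume form as $g$. We identify the bundles of $g_h$, and of conformal multiples of $g$, with those of $g$ by using corresponding orthonormal frames.

We use the following standard facts [Be, PR, Se, KK].

**(F1)** If $\hat g=\rho^{-2}g$, then $\hat W^+=\rho^2W^+$, $\hat\delta(\rho^3\psi)=\rho^4\delta\psi$ and $\hat T(\rho^{-1}\eta)=T\eta$.

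**(F2)** The operator $\delta\oplus T:\Gamma(V\oplus\Lambda)\to\Gamma(U)$ is elliptic. For compactly supported $\eta$, the Ricci identity gives
$$\int\langle W^+,\eta\cdot\psi\rangle+\langle\delta\psi,T\eta\rangle=0 .$$
Here $\eta\cdot\psi$ is a fixed nonzero multiple of the infinitesimal rotation of $\psi$ by $\eta\in\Lambda\cong\mathfrak{so}(\Lambda)$. Thus $\langle\eta\cdot\psi,\psi\rangle=0$, and $\eta\mapsto\eta\cdot\psi$ is injective when $\psi$ is simple.

**(F3)** Solutions of $T\eta=0$ are conformal Killing forms, and are determined by their 2-jet at a point. On $\mathbb R^4$ they form a space $\mathcal K$ of polynomials of degree at most 2. Since there are no cubic solutions, $\nabla^3\eta$ is a linear function of $\nabla^2T\eta$ on $\mathbb R^4$.

**(F4)** Let $P$ be the linearization of $h\mapsto W^+(g_h)$. Then $(P,\mathrm{div})$ is elliptic, so $P^*$ has injective symbol. If $W^+=0$, then $P$ annihilates the trace-free part of every Lie derivative of $g$.

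For a triple $\mathbf s=(g,\psi,f)$, set
$$\mathcal F(\mathbf s)=(W^+_g-f\psi,\ \delta_g\psi),\qquad G_{\mathbf s}\eta=(\eta\cdot\psi,\ T_g\eta).$$
A *solution* is a zero of $\mathcal F$. Solutions are preserved by
$$(g,\psi,f)\mapsto(\rho^{-2}g,\rho^3\psi,\rho^{-1}f),$$
and by $(\psi,f)\mapsto(a\psi,f/a)$ for constants $a>0$. Taking $\rho=f$ shows that **a solution with $f>0$ gives a metric $f^{-2}g$ with $\delta W^+=0$.**

By (F2), every triple satisfies
$$\langle\mathcal F(\mathbf s),G_{\mathbf s}\eta\rangle_{L^2}=0.\tag{2.1}$$
On a closed manifold it therefore suffices to solve $\mathcal F(\mathbf s)+G_{\mathbf s}\eta=0$.

Let $L$ be the linearization of $\mathcal F$ in $(h,\psi)$. We write dual sections as $y=(Z,\Phi)\in\Gamma(V\oplus U)$. Under conformal change they transform to $(\rho^2Z,\Phi)$. The system $(L^*,G^*)$ is overdetermined elliptic, of order 2 in $Z$ and order 1 in $\Phi$.

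At a solution, differentiating (2.1) gives $L^*G=0$. At a solution with $f=0$, the equation $L^*y=0$ consequently implies
$$\delta^*\Phi=0,\qquad\text{and}\qquad P^*(Z-\eta\cdot\psi)=0\ \text{ whenever }\Phi=T\eta.\tag{2.2}$$
In particular, at such a solution $P^*(\xi\cdot\psi)=0$ whenever $T\xi=0$.

**Smoothing.** We will twice find a small zero $\mathbf x_*$ of a smooth map $\mathcal E$ between Sobolev spaces. In both cases $\mathcal E$ is a weighted form of $\mathcal F+G\eta$, in variables $(h,\phi,u,\eta)$, where $\phi$ and $u$ perturb $\psi$ and $f$. In both cases $D\mathcal E(\mathbf x_*)$ is onto. *Then there are zeros arbitrarily near $\mathbf x_*$ whose triples are smooth.*

Indeed, $\mathbf x\mapsto(\mathcal E(\mathbf x),\mathrm{div}\,h,u)$ is Fredholm, by (F2) and (F4). So there is a finite-dimensional space of smooth pairs $\sigma$ such that
$$(\mathbf x,\sigma)\mapsto\big(\mathcal E(\mathbf x),(\mathrm{div}\,h,u)-\sigma\big)$$
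is a submersion at $(\mathbf x_*,0)$. Submersions are open and smooth sections are dense. Hence there are nearby zeros with $\mathrm{div}\,h$ and $u$ smooth. Elliptic bootstrapping in $W^+=f\psi$, $\delta\psi=0$ then makes $h$ and $\psi$ smooth.

## 3. An unobstructed solution on the four-sphere

**Proposition 3.1.** *On the standard $S^4$ there are a smooth solution $(g_1,\psi_1,f_1)$ with $f_1\ge0$, a point $p$, and a nonempty open set $O$, such that:*

* *(a) $f_1=0$ near $p$, and $c=\psi_1(p)$ is simple and invertible;*
* *(b) $f_1>0$ and $\psi_1\ne0$ on $\overline O$;*
* *(c) if $L^*y=0$, $G^*y=0$, and $\langle Z,\psi_1\rangle=0$ on $O$, then $y=0$.*

We glue a Kähler cap to a conformally flat piece.

### 3.1. The cap

Choose a metric $g_\Sigma=d\sigma^2+\varphi(\sigma)^2d\theta^2$ on $\mathbb R^2$ as follows. Start with a disc of nonnegative curvature, and continue with a long flat cylinder. Then let $v=\varphi'/\varphi$ decrease smoothly from $0$ to $-1$, with $v=-1$ exactly when $\sigma\ge\sigma_0$. The Gauss curvature $-v'-v^2$ exceeds $-1$ for $\sigma<\sigma_0$. The region $\sigma\ge\sigma_0$ is a hyperbolic cusp.

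Let $A(\sigma)$ increase slowly from $0$ to $1/2$ along the flat cylinder, and write $d(A\,d\theta)=e\,\omega_\Sigma$. Let $\tau\in[-1,1]$ and $\vartheta$ be the height and longitude on $S^2$. On $\mathbb R^2\times S^2$, take the Calabi metric
$$(1+\tau e)g_\Sigma+\frac{d\tau^2}{1-\tau^2}+(1-\tau^2)(d\vartheta+A\,d\theta)^2 .$$
It is Kähler, with form $\omega=\omega_\Sigma+d(\tau(d\vartheta+A\,d\theta))$, and the projection to $\mathbb R^2$ is holomorphic. If the cylinder is long enough, $e$ is $C^2$-small. Then the scalar curvature satisfies $s>0$ for $\sigma<\sigma_0$ and $s=0$ for $\sigma\ge\sigma_0$. The end is a flat $S^2$-bundle over the cusp, whose holonomy is a rotation by $\pi$.

Let $\psi_\omega\in\Gamma(V)$ have eigenvalue $2$ on $\omega$ and $-1$ on $\omega^\perp$. It is parallel, and $W^+=\frac s{12}\psi_\omega$. So we have a solution with $f=s/12$, which we call the *cap*.

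Call a sequence of sections *bounded* if it is bounded in every $H^k$, and *null* if it tends to zero in every $H^k$. By interpolation, a bounded sequence tending to zero in $L^2$ is null.

**Lemma 3.2.** *Let $y=(Z,\Phi)$ be a bounded sequence of compactly supported sections on the cap. If $L^*y$, $G^*y$ and $f\langle Z,\psi_\omega\rangle$ are null, then $y$ is null.*

*Proof.* We first put the linearization in triangular form. Consider an almost Hermitian structure $(\omega,J)$ with canonical bundle $K$. Let $\Omega$ be a local $(2,0)$-form with $|\mathrm{Re}\,\Omega|=|\omega|$. Define $\psi$ by
$$\psi(\omega)=2\omega,\qquad\psi(\Omega)=-\Omega+q\bar\Omega,\qquad q\in\Gamma(\bar K^2).$$
Write $\nabla\Omega=-ia\otimes\Omega+ib\otimes\omega$, and let $D$ be the exterior derivative coupled to $a$. Then $D\Omega=ib\wedge\omega$, so $n=b^{0,1}$ represents the Nijenhuis tensor.

Regard $\psi$ as a $\Lambda$-valued 2-form, so that $\delta\psi=-*d^\nabla\psi$. Modulo terms bilinear in $(b,q)$, the components of $d^\nabla\psi$ are
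$$3\,d\omega\qquad\text{and}\qquad-3ib\wedge\omega+Dq\wedge\bar\Omega .$$
The first component and the $(1,2)$-part of the second are coordinates on $U$. The curvature formula for $\Lambda$ shows that the $(0,2)$-part of $W^+(\Omega)$ is $-(Db)^{0,2}$.

Define $\mathcal Dq\in\Omega^{0,1}(\bar K)$ by $3i\,\mathcal Dq\wedge\omega=Dq\wedge\bar\Omega$. Up to conjugation and a parallel isomorphism, $\mathcal D$ is $\bar\partial$ on $K^2$. On the cap, Stokes' theorem gives
$$\int\bar q\,Dn\wedge\Omega=3\int i\,\overline{\mathcal Dq}\wedge n\wedge\omega ,$$
and the Hermitian form $\int i\,\bar n\wedge n\wedge\omega$ is positive. Up to constant factors, three components of the linearization at the cap are therefore
$$E_1=d\dot\omega,\qquad E_2=\dot n-\mathcal Dq,\qquad E_3=-c_0\mathcal D^*\dot n-fq,\qquad c_0>0.$$
Here $\dot n$ is $\bar\partial\dot J$, up to a parallel isomorphism. The remaining components are $E_4\in\mathbb R\psi_\omega$ and $E_5\in\Lambda\cdot\psi_\omega$.

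Subtract $G\eta$ from $y$, with $\eta\perp\omega$ determined algebraically, to remove the component dual to $E_5$. This does not change $L^*y$. Write the pairing with the remaining section as
$$\int\alpha\wedge E_1+\langle\nu,E_2\rangle+\langle\zeta,E_3\rangle+zE_4 .$$
By conformal covariance, and because $fz$ is null, we may also test against metric variations that are not trace-free. We use four kinds of variation.

*Kähler potentials.* Only $E_4$ changes. So $\mathcal S^*z$ is null, where $\mathcal S$ is the linearized scalar curvature. On the end, $\mathcal S^*$ is a constant multiple of
$$(\Delta_1+\Delta_2)^2+2\Delta_1-2\Delta_2 ,$$
where $\Delta_1,\Delta_2$ are the nonnegative Laplacians of the cusp and the sphere. This operator is at least $1/2$ on compactly supported functions, since $\Delta_1\ge1/4$ and $\Delta_2(\Delta_2-2)\ge0$.

Any local limit of $z$ vanishes for $\sigma<\sigma_0$. Near $\sigma=\sigma_0$ it thus solves the elliptic equation of the exact cusp product, whose coefficients are analytic. So it vanishes everywhere. Cutting off to the end now shows that $z$ is null.

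*Real $(1,1)$-forms $\dot\omega$.* We find that $(d\alpha)^{1,1}$ is null. Since $\|d^+\alpha\|_2=\|d^-\alpha\|_2$, all of $d\alpha$ is null.

The Hodge Laplacian on 1-forms of the cap has a positive lower bound. Its essential spectrum stays away from zero, because that of a hyperbolic cusp starts at $1/4$. Moreover, an $L^2$ harmonic 1-form on the simply connected cap is the differential of a harmonic function of finite energy. Such a function is constant on a complete manifold of finite volume.

Hence $\alpha-dv$ is null for the bounded sequence $v=d^*\Delta^{-1}\alpha$. The section $G(v\omega)$ has only an $\alpha$-component, which is a nonzero constant multiple of $dv$. After subtracting a multiple of it, we may assume that $\alpha$ is null.

*Variations of $J$.* We find that $\bar\partial^*(\nu-c_0\mathcal D\zeta)$ is null, where $\bar\partial^*$ acts on $\Omega^{0,2}(T^{1,0})$. The Hodge star identifies this operator with $\bar\partial$ on $K\otimes\Lambda^{1,0}$. On each fibre $\mathbb{CP}^1$ this bundle is $\mathcal O(-2)\oplus\mathcal O(-4)$, which has no holomorphic sections. The resulting fibrewise estimate $\|\cdot\|_2\le C\|\bar\partial\,\cdot\|_2$ is uniform. So $\nu-c_0\mathcal D\zeta$ is null.

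*Variations of $q$.* We find that $\mathcal D^*\nu+f\zeta$ is null. Hence
$$c_0\|\mathcal D\zeta\|_2^2+\int f|\zeta|^2\to0 .$$
Since $f\ge0$ and $K^2$ is $\mathcal O(-4)$ on the fibres, $\zeta$ is null. So is $\nu$.

The original sequence is therefore $G\eta$ plus a null sequence, with $\eta$ bounded. Thus $\|y\|_2^2=\langle G^*y,\eta\rangle+o(1)\to0$. ∎

### 3.2. The conformally flat piece

Let $\Gamma$ be the group of order 6 acting on $S^3\subset\mathbb C^2$, generated by $z\mapsto e^{2\pi i/3}z$ and $z\mapsto\bar z$. Put $p_j=(e^{2\pi ij/3},0)$ and $N=S^3\setminus\{p_0,p_1,p_2\}$. Let $r$ be the distance to the nearest $p_j$.

On $\mathbb R\times S^3$, with metric $dt^2+g_{S^3}$, identify $\Lambda$ with $TS^3$. A $t$-independent $\psi$ satisfies $\delta\psi=0$ exactly when it is a trace-free Codazzi tensor. A $t$-independent $\eta$ satisfies $T\eta=0$ exactly when $\nabla\eta$ is a multiple of the identity. On $S^3$, these $\eta$ are the gradients of the linear functions $l_e=\langle e,\cdot\rangle$.

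Since $\sum p_j=0$, there is a $\Gamma$-invariant solution of
$$\mathrm{tr}\nabla^2w+3w=-4\pi\sum\delta_{p_j}.$$
Then $\psi=\nabla^2w+w\,g_{S^3}$ and $f=0$ define a solution on $\mathbb R\times N$. Near $p_j$, the function $w-\cos2r/\sin r$ is smooth. Hence
$$\psi=\psi_{\rm rad}+\text{smooth},\qquad\psi_{\rm rad}=\sin^{-3}r\,(3\,dr^2-g_{S^3}).$$

The tensor $\psi$ is simple and invertible at some point near $p_0$. To see this, note that $w-\cos2r/\sin r$ is not linear, because $w$ is analytic and has a pole at $p_1$. Modulo linear functions, its leading Taylor term is thus a harmonic polynomial of degree at least 2. The tangential trace-free Hessian of such a polynomial is not identically zero. It splits the double eigenvalue of $\psi_{\rm rad}$.

Rescale to $\hat g=\varrho^{-2}(dt^2+g_{S^3})$, where $\varrho>0$ is $\Gamma$-invariant and equals $\sin r$ near the punctures. Each end is then a Kähler product of a hyperbolic surface and $S^2$, with $\omega$ corresponding to $\partial_r$. On it, $\hat\psi=\psi_\omega+O(r^3)$. Fix a cutoff $\chi(r)$ supported in the ends and equal to 1 for small $r$.

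**Lemma 3.3.** *Let $y$ be $t$-independent and $\Gamma$-invariant, and lie in every $H^k([0,1]\times N,\hat g)$. Suppose that, with respect to $\hat g$, we have $L^*y=0$, $G^*y=0$ and $y\perp G(\chi\omega)$. Then $y=0$.*

*Proof.* Transform $y$ to the product metric. Then $Z\in L^2(S^3)$, and $\Phi\in H^2(S^3)$ with $\Phi(p_j)=0$. By (2.2), $\delta^*\Phi=0$ on $S^3$.

On $t$-independent sections, $\delta\oplus T$ is an elliptic differential operator on $S^3/\mathbb Z_3$. Its index is zero because the dimension is odd [AS]. The images of $\delta$ and $T$ are orthogonal. The Weitzenböck formula shows that $S^3$ has no trace-free Codazzi tensors, and no nonzero $\nabla l_e$ is $\mathbb Z_3$-invariant. So $\delta\oplus T$ is invertible. It follows that $\Phi=T\eta$ for a $\Gamma$-invariant $\eta\in H^3(S^3)$.

Put $e=\eta(p_0)$. Since $T\eta(p_0)=0$, near $p_0$ we can write
$$\eta=\nabla l_e+\lambda\sin r\,\partial_r+\eta',$$
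where $\lambda\in\mathbb R$ and the 1-jet of $\eta'$ vanishes at $p_0$. Hardy's inequality gives $r^{k-3}\nabla^k\eta'\in L^2$ for $k\le3$.

The tensor $Z'=Z-\eta\cdot\psi$ satisfies $P^*Z'=0$ on $N$. Since $\partial_r\cdot\psi_{\rm rad}=0$, near $p_0$ it equals $-Z_e$ modulo $L^2$, where $Z_e=\nabla l_e\cdot\psi_{\rm rad}$. The Codazzi equation and $\nabla^2l_e=-l_eg$ give $\mathrm{div}\,Z_e=0$.

*We claim that $e=0$.* The Hopf field $\Theta=(-z_2,z_1)$ is Killing and $\Gamma$-invariant, and $\mathrm{curl}\,\Theta=\pm2\Theta$. Write $\Theta=\mathrm{curl}\,B$, subtracting a gradient so that $B(p_j)=0$. Let $\Theta_\epsilon=\mathrm{curl}(\chi_\epsilon B)$, where $\chi_\epsilon$ vanishes for $r\le\epsilon$ and equals 1 for $r\ge2\epsilon$.

For a $t$-independent 1-form $B'$, the curvature formula for $(dt+B')^2+g_{S^3}$ shows that $P(dt\odot B')$ is a fixed nonzero multiple of $\mathcal L_{\mathrm{curl}B'}g_{S^3}$. Hence
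$$\int\langle Z',\nabla\Theta_\epsilon\rangle=0 .$$
The integrand is supported in the shells $\epsilon\le r\le2\epsilon$. There $\|\nabla\Theta_\epsilon\|_2=O(\epsilon^{1/2})$, so the $L^2$ part of $Z'$ contributes $o(1)$. The three singular parts contribute equally. Up to a nonzero constant, each contributes the flux
$$\int_{r=2\epsilon}\sin^{-3}r\,\langle\Theta,\nabla l_e\times\partial_r\rangle=\frac{4\pi}3\langle e,\mathrm{curl}\,\Theta(p_0)\rangle .$$
So $e\perp\Theta(p_0)$. But $e$ is fixed by conjugation, whose fixed line in $T_{p_0}S^3$ is spanned by $\Theta(p_0)$. This proves the claim.

Now $Z'\in L^2(S^3)$. So $P^*Z'\in H^{-2}$ is a sum of Dirac masses at the $p_j$, with no derivatives. It annihilates trace-free Lie derivatives of the metric along $t$-independent vector fields on $\mathbb R\times S^3$. These take arbitrary values at the $p_j$, so $P^*Z'=0$ on $S^3$.

On $t$-independent tensors, $P$ is onto. We have already obtained all $\mathcal L_{\mathrm{curl}B'}g_{S^3}$. For product metrics, $W^+$ is proportional to the trace-free Ricci tensor of the three-dimensional factor. Conformal variations of $g_{S^3}$ therefore give all trace-free Hessians. Transverse trace-free variations $h$ give a nonzero multiple of $(\nabla^*\nabla+2)h$. These three families span, so $Z'=0$.

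Returning to $\hat g$, we have shown that $y=G(\eta''+\lambda\chi\omega)$ with $\eta''\in H^1(\hat g)$. The hypotheses make $y$ orthogonal to itself. ∎

### 3.3. Proof of Proposition 3.1

**The manifold.** For small $\ell>0$, divide $\mathbb R\times N$ by $\mathbb Z_3$ and by $(t,z)\mapsto(t+\ell,\bar z)$. The quotient has one end, with metric
$$\sin^{-2}r\,(dt^2+dr^2)+g_{S^2}$$
and holonomy a rotation by $\pi$. In the coordinates $t=-\ell\theta/2\pi$ and $r=\ell/(2\pi\varphi)$, the end of the cap has the same form, with $r$ in place of $\sin r$.

Join the two pieces over $\sigma_0+1\le\sigma\le\sigma_0+2$, where $r\sim\ell$. There we interpolate the surface metrics and the fields $\psi$. This gives a closed manifold $Y_\ell$ with a triple $(g,\psi,f)$ such that $\mathcal F=O(\ell^2)$ in every $H^k$.

The manifold $Y_\ell$ is the standard $S^4$. Conjugation on $L(3,1)$ is the covering involution of the double branched cover of the trefoil [Sch]. By Zeeman's theorem [Ze], the mapping torus of this involution on punctured $L(3,1)$ is the exterior of the 2-twist-spun trefoil. We have attached $D^2\times S^2$ to this exterior. The result is $S^4$ or its Gluck twist along the knot [Gl]. Gordon [Go] proved that Gluck twists along twist-spun knots are diffeomorphic to $S^4$.

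All coefficients on $Y_\ell$ have uniformly bounded derivatives. Unwrapping the $t$-circle gives local covers of bounded geometry and degree at most $C/\ell$. So elliptic $L^2$ estimates are uniform, while
$$\|\cdot\|_{C^k}\le C_k\ell^{-1/2}\|\cdot\|_{H^{k+3}}.\tag{3.1}$$

**The linear estimate.** Extend $\chi\omega$ by $\omega$ over the cap. For $(h,\phi,u,\eta)\in H^{10}$ and $\lambda\in\mathbb R$, define
$$\mathcal E=\mathcal F(\mathbf s)+G_{\mathbf s}(\eta+\lambda\ell^{-1/2}\chi\omega)\in H^8\oplus H^9,\qquad\mathbf s=(g_h,\psi+\phi,f(1+u)).$$
Let $\mathcal A=D\mathcal E(0)$ and $\beta_\ell=\ell^{-1/2}G(\chi\omega)$. Then
$$\mathcal A^*y=\big(L^*y,\,-f\langle Z,\psi\rangle,\,G^*y,\,\langle y,\beta_\ell\rangle_{L^2}\big).$$
Where $\chi=1$, the section $G\omega$ is $O(r^3)$, and it vanishes on the cap. The volume element on the neck is comparable to $\ell r^{-2}dr$. So $\beta_\ell$ is bounded, and its $L^2$ norm on $\{r<r_*\}$ tends to zero with $r_*$, uniformly in $\ell$.

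We claim that $\|y\|_2\le C\|\mathcal A^*y\|_2$ for small $\ell$. Otherwise there are unit eigensections $y_\ell$ of $\mathcal A\mathcal A^*$, with $\ell\to0$, whose eigenvalues tend to zero. By ellipticity, $y_\ell$ is bounded and $\mathcal A^*y_\ell$ is null.

The lifts of $\ell^{1/2}y_\ell$ subconverge locally on $\mathbb R\times N$. The limit is $t$-independent and satisfies all the hypotheses of Lemma 3.3, so it is zero. Hence $\|y_\ell\|_{L^2(r\ge r_\ell)}\to0$ for some $r_\ell\to0$ with $r_\ell/\ell\to\infty$.

Cut $y_\ell$ off on $r_\ell\le r\le2r_\ell$, and regard the inner part as a sequence on the cap. On its support, our operators differ from those of the cap by $O(r_\ell^2)$. By Lemma 3.2 this sequence is null. That contradicts $\|y_\ell\|_2=1$ and proves the claim.

**The solution.** The right inverse $\mathcal A^*(\mathcal A\mathcal A^*)^{-1}$ is thus uniformly bounded. By (3.1),
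$$\|D\mathcal E(\mathbf x)-\mathcal A\|\le C\ell^{-1/2}\|\mathbf x\|\qquad\text{for }\|\mathbf x\|\le\ell^{1/2}.$$
Since $\mathcal E(0)=O(\ell^2)$, the contraction principle gives a zero of norm $O(\ell^2)$ at which $D\mathcal E$ is onto. By (2.1) and smoothing, we obtain a smooth solution $(g_1,\psi_1,f_1)$.

The perturbation is uniformly small. So $f_1\ge0$, the set $\{f_1>0\}$ is $\{\sigma<\sigma_0\}$, and $\psi_1\ne0$ there. Property (a) holds at a point found in §3.2.

The total form $\eta+\lambda\ell^{-1/2}\chi\omega$ lies in $\ker G$. It vanishes near $p$, hence everywhere by (F3). Surjectivity of $D\mathcal E$ therefore gives (c) with $\{f_1>0\}$ in place of $O$. Since $\ker L^*\cap\ker G^*$ is finite-dimensional, some relatively compact open subset $O$ suffices. ∎

## 4. Arrangements of poles in flat space

Fix $c$ from Proposition 3.1. Quaternionic inversion $x\mapsto x^{-1}$ is conformal and preserves orientation. By (F1), it transforms the constant field $c$ into a divergence-free field
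$$\Pi(x)=|x|^{-6}R(x/|x|)\,c .$$
Here $R$ is the five-dimensional irreducible representation of the unit quaternions, possibly precomposed with $x\mapsto\bar x$. That convention does not matter below.

**Lemma 4.1.** *Let $Y$ be a smooth $V$-valued function near $0$, and let $\psi=a\Pi+O(1)$ with $a>0$. If $\langle Y,\psi\rangle\ge0$, then the 2-jet of $Y$ at $0$ vanishes.*

*Proof.* Passing to the leading Taylor term, we may assume that $Y$ is a homogeneous polynomial of degree at most 2 with $\langle Y,Rc\rangle\ge0$ on $S^3$.

Write $V_k=\mathrm{Sym}^k\mathbb C^2$, so that $V\otimes\mathbb C=V_4$. Polynomials of degree at most 2 on $S^3$ are matrix coefficients of $V_0,V_1,V_2$. By Peter–Weyl and Clebsch–Gordan, the map $Y\mapsto\langle Y,Rc\rangle$ is $\bigoplus_{l=2}^6\mathrm{id}_{V_l^*}\otimes m_l$. Here $m_l$ sends $(v_k)$ to $\sum_k\mathrm{pr}_l(c\otimes v_k)$, where $k\le2$ runs over the values with $V_l\subset V_4\otimes V_k$.

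The value $l=0$ does not occur. So $\langle Y,Rc\rangle$ has mean zero, and therefore vanishes. It remains to check that each $m_l$ is injective. Up to nonzero constants:

* $m_6$ and $m_5$ are multiplication by the binary quartic $c$.
* $m_3(v_1)$ is the derivative of that quartic along $v_1$. It can vanish for $v_1\ne0$ only if $c$ is a fourth power. Then $c$ would be a nilpotent matrix, which is excluded.
* $m_4(v_0,v_2)=v_0c+v_2\cdot c$. This is injective because $c$ is simple.
* $m_2(v_2)=c(v_2)$. This is injective because $c$ is invertible. ∎

A *configuration* is a 1-separated set of *centres* $x_j\in\mathbb R^4$ whose closed unit balls cover $\mathbb R^4$, together with rotations $Q_j\in SO(4)$. Let $\psi_j$ be the image of $\Pi$ under $x\mapsto x_j+Q_jx$. The sum $\psi^0=\sum\psi_j$ converges because $6>4$. There are $r_0<1/4$ and $C$, independent of the configuration, such that
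$$|\xi\cdot\psi^0(x)|\ge C^{-1}|\xi|\,|x-x_j|^{-6}\qquad\text{for }\xi\in\Lambda,\ \ 0<|x-x_j|\le r_0.\tag{4.1}$$

Fix an open ball $\mathsf B$ with closure in $\{0<|x|<r_0\}$. A *design* is a finite set $S\subset\mathsf B$ together with a number $0<a\le1/|S|$. It adds to each centre $x_j$ the *satellites* $v\in x_j+Q_jS$. The field $\psi_v$ of a satellite is $a$ times the translate of $\psi_j$ with pole at $v$.

Centres and satellites are both called *poles*. Put $\psi=\sum_v\psi_v$, summed over all poles, and let $\rho$ be the distance to the set of poles. With the flat metric and $f=0$, this is a solution away from the poles.

**Proposition 4.2.** *There is a design with the following property, for every configuration. Suppose that away from the poles*
$$L^*y=0,\qquad\langle Z,\psi\rangle\ge0,\qquad|\nabla^kZ|\le C_k\rho^{-5/2-k},\qquad|\nabla^k\Phi|\le C_k\rho^{5/2-k}.$$
*Then $y=G\eta$ with $|\eta|\le C\rho^{7/2}$.*

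*Proof.* The first three steps apply to any design.

**Step 1: a potential.** The section $\Phi$ is bounded and $C^2$ on $\mathbb R^4$, and $\delta^*\Phi=0$. By the Ehrenpreis–Malgrange theorem [Eh], $T\eta=\Phi$ is solvable if $A\Phi=0$ for every constant-coefficient operator $A$ with $AT=0$.

We may take $A$ homogeneous. It has positive order, since the values of $T\eta$ span $U$. For real nonzero covectors, the kernel of the symbol of $\delta^*$ is the image of the symbol of $T$. So the Fourier transform of $A\Phi$ is supported at the origin, and $A\Phi$ is a polynomial. A polynomial that is a sum of positive-order derivatives of bounded functions is zero. Thus $\Phi=T\eta$. By (F3), $|\nabla^3\eta|\le C\rho^{1/2}$.

**Step 2: data at the poles.** Let $\eta_v$ be the quadratic Taylor polynomial of $\eta$ at a pole $v$. The 1-jet of $\Phi$ vanishes at $v$, so $\eta_v\in\mathcal K$. Also $\eta-\eta_v=O(|x-v|^{7/2})$. Put
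$$Y_v=Z-(\eta-\eta_v)\cdot\psi .$$
By (2.2), $P^*Y_v=0$ away from the poles. Near $v$ we have $Y_v=O(\rho^{-5/2})$, so $P^*Y_v$ is at most a Dirac mass at $v$. This mass annihilates trace-free Lie derivatives, whose values at $v$ are arbitrary. Hence it is zero, and $Y_v$ is smooth near $v$.

Since $\langle Y_v,\psi\rangle=\langle Z,\psi\rangle\ge0$, Lemma 4.1 applies. Writing $J^2_v$ for the 2-jet at $v$, we have
$$J_v^2Y_v=0,\qquad Y_v-Y_{v'}=(\eta_v-\eta_{v'})\cdot\psi.\tag{4.2}$$

**Step 3: a norm.** Let $I_j$ consist of the centres in $B(x_j,10)$ and their satellites. Put
$$\widetilde Y_j=Y_j-\sum_{v\in I_j}(\eta_j-\eta_v)\cdot\psi_v .$$
By (4.2), $\widetilde Y_j$ is a smooth solution of $P^*\widetilde Y_j=0$ on $B(x_j,9)$. Define
$$\mathcal N=\sup_j\Big(\sup_{B(x_j,2)}|\widetilde Y_j|+\max_{v\in I_j}\sup_{B(x_j,1)}|\eta_v-\eta_j|\Big).$$
This is finite. The second term is bounded because $\nabla^3\eta$ is. For the first, $\widetilde Y_j=O(\rho^{-5/2})$ on $B(x_j,4)$, uniformly in $j$, and interior estimates apply.

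A point of $B(x_j,4)$ lies within distance 1 of some centre $x_k$. In $\widetilde Y_j-\widetilde Y_k$, the terms from poles in $I_j\cap I_k$ cancel. All other poles are at distance at least 4 from that point. Therefore
$$\sup_{B(x_j,4)}|\widetilde Y_j|\le C\mathcal N,\tag{4.3}$$
with $C$ independent of the design and the configuration.

It suffices to find a design that forces $\mathcal N=0$. In that case all $\eta_v$ agree, and we may subtract their common value from $\eta$. Then $Y_v=0$, so $y=G\eta$ with the required bound.

**Step 4: choice of design.** Take sets $S_n$ that become dense in $\mathsf B$. Let $s_n$ be the least distance between points of $S_n$, and choose $a_n$ so that $a_n|S_n|s_n^{-8}\to0$.

Suppose each of these designs admits an example with $\mathcal N\ne0$. Normalize so that $\mathcal N=1$. Translate so that the expression defining $\mathcal N$ is at least $1/2$ at a centre placed at the origin.

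Along a subsequence, the configurations converge locally, and the differences $\eta_j-\eta_k$ between centres converge. By (4.3), each $\widetilde Y_j$ converges smoothly on compact subsets of $B(x_j,4)$. Put
$$Y_j^0=\widetilde Y_j+\sum_{\text{centres }k\in I_j}(\eta_j-\eta_k)\cdot\psi_k .$$

Let $v$ be a satellite of $x_j$. In $Y_v=Y_j-(\eta_j-\eta_v)\cdot\psi$, the terms containing $\psi_v$ cancel. The other satellites contribute $O(a_n|S_n|s_n^{-8})$ to the 2-jet at $v$. So (4.2) gives, uniformly in $v$,
$$J^2_v\big(Y_j^0-(\eta_j-\eta_v)\cdot\psi^0\big)\to0.\tag{4.4}$$

Pass to the limit. For every $x\in x_j+Q_j\mathsf B$ there is $\xi_x\in\mathcal K$ with $J^2_x(Y_j^0-\xi_x\cdot\psi^0)=0$. By (4.1), on this ball $Y^0_j=\xi\cdot\psi^0$ for a unique smooth $\xi$, and $J^2_x\xi=J^2_x\xi_x$. Thus $T\xi=0$, so $\xi\in\mathcal K$.

By analyticity, $Y_j^0=\xi\cdot\psi^0$ on $B(x_j,4)$ minus the centres. But $Y_j^0$ is bounded near $x_j$, and $\xi$ has degree at most 2. So (4.1) forces $\xi=0$, and $Y_j^0=0$.

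The poles of $Y_j^0$ must then be absent, which gives $\eta_k=\eta_j$ when $|x_k-x_j|<4$. Such pairs connect all the centres. Hence all limiting differences between centres vanish, and so do all limits of $\widetilde Y_j$. Finally, (4.4) and (4.1) give $\eta_v-\eta_j\to0$, uniformly over the satellites $v$ of each fixed centre $x_j$. This contradicts the normalization at the origin. ∎

We fix this design from now on.

## 5. Proof of the theorem

We may assume that $M$ is connected.

### 5.1. The approximate solution

For small $d>0$, choose a maximal 1-separated set of centres in $(M,d^{-2}g_0)$, with an oriented orthonormal frame at each. Add satellites using the exponential map, and give them the parallel transported frames. There are $O(d^{-4})$ poles.

At each pole $v$, take normal coordinates $x$ and the field $a_v\Pi(x)$. Here $a_v=1$ for centres and $a_v=a$ for satellites. Cut this field off where $|x|$ is a fixed small multiple of $1/d$. Its divergence is $O(d^2|x|^{-5})$. Let $\psi$ be the sum of these fields, and put $f=0$.

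Put $\epsilon=d^8$. At each pole attach a copy of the sphere of Proposition 3.1 by $x'=\epsilon x^{-1}$, where $x'$ are normal coordinates at $p$. Rescale its metric conformally, by the factor $|x|^4/\epsilon^2$ near $p$. Multiply its field by $a_v\epsilon^{-3}$, and divide its function $f$ by the same constant.

In the coordinates $x$, the metric and field of the sphere now agree with the Euclidean metric and $a_v\Pi$, up to relative error $O(\epsilon/|x|)$. Interpolate on $\sqrt\epsilon\le|x|\le2\sqrt\epsilon$. We obtain a triple on a manifold $X_d$. Since the summands are standard spheres, $X_d$ is diffeomorphic to $M$ by a map that is the identity outside the balls $|x|\le2\sqrt\epsilon$.

Choose a smooth function $0<\rho\le1$ that equals $|x|$ on the necks. It should be comparable to 1 away from the poles, and equal to $\epsilon$ times a fixed function on the body of each sphere. Transform the triple conformally by $\rho$, and call the result $(\hat g,\hat\psi,\hat f)$.

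The necks are now nearly cylindrical. Uniformly in $d$, the metric $\hat g$ has bounded geometry and polynomial volume growth. The tensors $\rho^3\hat\psi$, $\rho^{-3}\hat f$ and $\nabla\log\rho$ are bounded with all derivatives. Call the copies of $O$ the *cores*. On them, $\rho^{-3}\hat f$ is bounded below by a positive constant.

Let $\mathcal X=W^{2,8}\oplus W^{1,8}\oplus W^{1,8}\oplus W^{1,8}$, with norms taken in $\hat g$. For $\mathbf x=(h,\phi,u,\eta)\in\mathcal X$, set
$$\mathbf s=\big(\hat g_{\rho^{1/2}h},\ \hat\psi+\rho^{-5/2}\phi,\ \hat f+\rho^{7/2}u\big),\qquad\mathsf M=\mathrm{diag}(\rho^{1/2},\rho^{-5/2}),$$
$$\mathcal E(\mathbf x)=\mathsf M^{-1}\mathcal F(\mathbf s)+\mathsf M\,G_{\mathbf s}(\rho^{5/2}\eta)\in L^8 .$$
The two summands are orthogonal by (2.1). So zeros of $\mathcal E$ give solutions.

Write $\mathcal A=D\mathcal E(0)$, and let $\mathcal G=\mathsf MG\rho^{5/2}$ be its restriction to the variable $\eta$. These operators have uniformly bounded coefficients. The uniform embedding $W^{1,8}\subset C^0$ gives
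$$\|D\mathcal E(\mathbf x)-\mathcal A\|\le C\|\mathbf x\|\qquad\text{for }\|\mathbf x\|\le1.\tag{5.1}$$

Outside the gluing balls, $|\mathcal E(0)|\le Cd^2\rho^{3/2}$, because $|x|^{-5}$ is summable over distant poles. On the interpolation annuli, $|\mathcal E(0)|\le C\epsilon^{1/4}=Cd^2$. Inside them, $\mathcal E(0)=0$. Summing over the poles gives
$$\|\mathcal E(0)\|_8\le Cd^{3/2}.\tag{5.2}$$

### 5.2. Limits

As $d\to0$, any sequence of base points in $X_d$ has a subsequence along which the normalized data converge smoothly. Up to conformal change and a constant rescaling of $(\psi,f)$, the limit is one of three solutions:

* **(I)** $\mathbb R^4$ minus the poles of a configuration with our design;
* **(II)** $\mathbb R^4\setminus\{0\}$, with coordinate $x'$, constant field $c$ and $f=0$;
* **(III)** the solution of Proposition 3.1 on $S^4\setminus\{p\}$.

We select base points as follows. Cover $X_d$ by unit balls $B_i$ with bounded overlap, such that the half balls still cover. Let $|i-k|$ denote the distance between the centres of $B_i$ and $B_k$.

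**Lemma 5.1.** *Fix $1<q<\infty$. Suppose that $\mathsf a_i,\mathsf b_i\ge0$ satisfy $\|\mathsf b\|_{\ell^q}/\|\mathsf a\|_{\ell^q}\to0$ as $d\to0$. Then there are indices $i_0$ with $\mathsf a_{i_0}>0$, and numbers $\kappa\to0$, such that for all $i$*
$$\mathsf a_i\le e^{\kappa|i-i_0|}\mathsf a_{i_0},\qquad\mathsf b_i\le o(1)\,e^{\kappa|i-i_0|}\mathsf a_{i_0}.$$

*Proof.* Put $\tilde{\mathsf a}_k=\max_ie^{-\kappa|i-k|}\mathsf a_i$, and define $\tilde{\mathsf b}$ in the same way. Polynomial volume growth gives $\|\tilde{\mathsf b}\|_q\le C_\kappa\|\mathsf b\|_q$, while $\tilde{\mathsf a}\ge\mathsf a$. Let $\kappa\to0$ slowly. Then some $k$ has $\tilde{\mathsf b}_k=o(\tilde{\mathsf a}_k)$. Let $i_0$ attain the maximum defining $\tilde{\mathsf a}_k$, and use the triangle inequality. ∎

As a first application, for small $d$ we have
$$\|\eta\|_2\le C\|\mathcal G\eta\|_2.\tag{5.3}$$
Otherwise, apply Lemma 5.1 to the $L^2(B_i)$ norms of $\eta$ and $\mathcal G\eta$. Elliptic estimates then produce a nonzero solution of $G\eta=0$ on a limit. But each limit has an open set where $\psi$ is simple. There $\eta=0$, so $\eta=0$ everywhere by (F3). This proves (5.3). The estimate passes to compactly supported sections on every limit.

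**Lemma 5.2.** *On a limit, let $y'$ be bounded with all derivatives, and put $y=(Z,\Phi)=\mathsf M^{-1}y'$. Suppose that $L^*y=0$, $\mathcal G^*y'=0$ and $\langle Z,\psi\rangle\ge0$. In case (III), suppose also that $\langle Z,\psi\rangle=0$ on $O$. Then $y'=0$.*

*Proof.* We first show that $y'=\mathcal G\eta'$ with $\eta'$ bounded. In case (I), after transforming to the flat metric, this is Proposition 4.2.

In cases (II) and (III), use the flat metric and $g_1$ respectively, and put $r=|x'|$. The bounds become
$$Z=O(r^{-3/2}),\qquad\Phi=O(r^{-5/2}).$$
We must show that $y=G\eta$ with $\eta=O(r^{-3/2})$. Cutting off a test section at radius $r$ produces an error $O(r^{1/2})$. So $L^*y=0$ holds across the puncture, in the sense of distributions.

In case (II), convolve $\Phi$ with the fundamental solution of $\delta\oplus T$, which is homogeneous of degree $-3$. This gives $\Phi=\delta\phi+T\eta$ with $\phi,\eta=O(r^{-3/2})$. Then $\delta^*\delta\phi=0$, so $\phi=0$ by Liouville's theorem. Likewise $P^*(Z-\eta\cdot c)=0$ gives $Z=\eta\cdot c$.

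In case (III), solve $G^*G\eta=G^*y$ in distributions on $S^4$. Then $y-G\eta$ is annihilated by $L^*$ and $G^*$, so it is smooth. It vanishes by Proposition 3.1(c). Since $c$ is simple, the identity $Z=\eta\cdot\psi_1$ gives the bound on $\eta$.

In all cases we now have $\mathcal G^*\mathcal G\eta'=0$ with $\eta'$ bounded. Let $\chi=e^{-\kappa\,\mathrm{dist}}$, with distance measured from a fixed point. Integration by parts and (5.3) give
$$\|\chi\eta'\|_2\le C\|\mathcal G(\chi\eta')\|_2=C\|[\mathcal G,\chi]\eta'\|_2\le C'\kappa\|\chi\eta'\|_2 .$$
Taking $\kappa$ small yields $\eta'=0$. ∎

### 5.3. Linear solvability with a sign constraint

Let $\mathcal C\subset\mathcal X$ be the closed convex cone defined by $u\ge0$ outside the cores.

**Proposition 5.3.** *There is $C$ such that, for small $d$, every $e\in L^8$ equals $\mathcal A\mathbf x$ for some $\mathbf x\in\mathcal C$ with $\|\mathbf x\|\le C\|e\|_8$.*

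*Proof.* Put $q=8/7$ and
$$H(y')=\sup\{\langle\mathcal A\mathbf x,y'\rangle:\mathbf x\in\mathcal C,\ \|\mathbf x\|\le1\}.$$
The image under $\mathcal A$ of the unit ball of $\mathcal C$ is convex and weakly compact. By Hahn–Banach, it suffices to prove $\|y'\|_q\le CH(y')$.

Suppose this fails along a sequence $d\to0$. Let $\mathsf a_i=\|y'\|_{L^q(B_i)}$. Let $\mathsf b_i$ be the supremum defining $H$, restricted to $\mathbf x$ supported in $B_i$. Testing with $\sum\mathsf b_i^{q-1}\mathbf x_i$, for nearly maximizing $\mathbf x_i$, gives $\|\mathsf b\|_q\le CH(y')$.

Apply Lemma 5.1, normalize so that $\mathsf a_{i_0}=1$, and pass to a limit based at $B_{i_0}$. The sections converge weakly in $L^q_{\rm loc}$ to a section $y'_\infty$ whose local $L^q$ norms are uniformly bounded.

The variables $h,\phi,\eta$ are unconstrained. So the corresponding components of $\mathcal A^*y'$ tend to zero locally, in $W^{-2,q}$, $W^{-1,q}$ and $W^{-1,q}$ respectively. They form an overdetermined elliptic system. Interior estimates and the compact embedding $L^q\subset W^{-1,q}$ show that the convergence is strong in $L^q_{\rm loc}$. Hence $y'_\infty\ne0$. By ellipticity it is bounded with all derivatives.

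The cone is preserved by multiplication by nonnegative cutoffs. Hence $\langle\mathcal A\mathbf x,y'_\infty\rangle\le0$ for every smooth compactly supported $\mathbf x$ in the limiting cone. The variable $u$ enters $\mathcal A$ as $(-u\rho^3\hat\psi,0)$. So $y'_\infty$ satisfies all the hypotheses of Lemma 5.2, and must vanish. This is a contradiction. ∎

### 5.4. The nonlinear equation

We use the usual Newton iteration in a cone; compare [Ro]. Start from $\mathbf x_0=(0,0,u_0,0)$, where $u_0>0$ is a constant so small that $\|\mathbf x_0\|\le d^{3/2}$. By Proposition 5.3, choose $\mathbf x_{k+1}-\mathbf x_k\in\mathcal C$ with
$$\mathcal A(\mathbf x_{k+1}-\mathbf x_k)=-\mathcal E(\mathbf x_k),\qquad\|\mathbf x_{k+1}-\mathbf x_k\|\le C\|\mathcal E(\mathbf x_k)\|_8 .$$
For small $d$, (5.1) and (5.2) give by induction
$$\|\mathbf x_k\|\le C'd^{3/2},\qquad\|\mathcal E(\mathbf x_{k+1})\|_8\le\tfrac12\|\mathcal E(\mathbf x_k)\|_8 .$$
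The limit $\mathbf x_*$ is a zero of $\mathcal E$. By (5.1) and Proposition 5.3, $D\mathcal E(\mathbf x_*)$ is onto.

The resulting function
$$f=\rho^3\big(\rho^{-3}\hat f+\rho^{1/2}u\big)$$
is strictly positive. Outside the cores, $\hat f\ge0$ and $u\ge u_0$. On the cores, $\rho^{-3}\hat f$ is bounded below and $u$ is uniformly small.

Positivity is an open condition in $\mathcal X$. Smoothing therefore gives a smooth solution $(g',\psi,f)$ on $X_d\cong M$ with $f>0$. The metric $g=f^{-2}g'$ satisfies $\delta_gW_g^+=0$.

It remains to check the two additional statements. Outside the gluing balls, $\hat g$ is conformal to $g_0$, and $h=O(d^{3/2})$ uniformly. The gluing balls have total $g_0$-volume $O(\epsilon^2)$. This proves (1).

By Proposition 3.1(b), each core contributes at least a fixed positive amount to the conformal invariant $\int|W^+|^2$. The number of cores tends to infinity as $d\to0$. Finally, $W^+_{g'}=f\psi$ is simple on a fixed open subset of each sphere, by Proposition 3.1(a). This proves (2). ∎
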